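\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\Th}{\Theta}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

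\title[Heating of a plasma by an alternating field]{Heating of a fully ionized plasma by an alternating field and the Langdon effect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A spatially homogeneous plasma in a time-periodic electric field is heated by Coulomb collisions between electrons and ions. We determine the large-time behavior of this process for the two-species Landau system and for the Landau-Lorentz equation, for fields of any amplitude and all data of finite energy and entropy. Every weak solution becomes Maxwellian, and its temperature is asymptotic to an explicit multiple of $t^{2/5}$. For large ion charge $Z$ we prove the effect predicted by Langdon in 1980: the electrons follow a self-similar profile $\exp(-C|v|^5/t)$ for $1\ll t\ll Z^{5/2}$, and a Maxwellian for $t\gg Z^{5/2}$. The proof compares the growth of energy with the production of entropy over each period of the field.
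\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kinetic equations for a driven plasma}

A spatially homogeneous plasma of electrons ($i=1$) and ions ($i=2$) in a prescribed electric field $E(t)$ is described by the Landau system
\begin{equation}\label{LS}
\pa_t f_i+\frac{e_i}{m_i}E\cdot\na f_i
=\sum_{j=1}^2\frac{n_jc_{ij}}{m_i}\dv\int_{\R^3}a(z)\na_{ij}\big[f_i(v)f_j(v_*)\big]\,dv_* .
\end{equation}
Here $f_i(t,\cdot)$ is a probability density on $\R^3$, and
\[
z=v-v_*,\qquad \na_{ij}=\frac{\na_v}{m_i}-\frac{\na_{v_*}}{m_j},\qquad
a(z)=\frac1{|z|}\Big(\Id-\frac{z\otimes z}{|z|^2}\Big).
\]
The masses $m_i$, the densities $n_i$ and the constants $c_{ij}=c_{ji}$ are positive. Of the charges we only require $e_1/m_1\neq e_2/m_2$.

For a neutral plasma with infinitely heavy ions of charge $Z$ one uses instead, in suitable units, the Landau-Lorentz equation
\begin{equation}\label{LL}
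\pa_tf+E\cdot\na f=\dv(a(v)\na f)+\eps Q(f,f),\qquad \eps=1/Z\in(0,1],
\end{equation}
where $Q(f,f)=\dv\int a(z)(\na_v-\na_{v_*})[f(v)f(v_*)]\,dv_*$.

We assume that $E$ is bounded, periodic, of mean zero and not identically zero. A change of units makes the period equal to one. The field shakes the two species against each other, and friction turns this motion into heat. This process, called inverse bremsstrahlung, is the basic mechanism by which a plasma absorbs laser light. Our aim is to find the rate of heating and the shape of the heated distribution.

\subsection{Reformulation}
We treat the two models together, and write $\CS$ for the set of moving species. For \eqref{LS} put
\[
\CS=\{1,2\},\qquad \eps=1,\qquad \ga_{12}=n_1n_2c_{12},\qquad \ga_{ii}=\tfrac12n_i^2c_{ii}.
\]
For \eqref{LL} put $\CS=\{1\}$, $f_1=f$, $f_2=\de_0$ and
\[
n_1=m_1=e_1=1,\qquad 1/m_2=e_2/m_2=0,\qquad \ga_{12}=1,\qquad \ga_{11}=\eps/2 .
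\]
The set of colliding pairs is $\CP=\{(1,2)\}\cup\{(i,i):i\in\CS\}$, and $F_{ij}$ denotes the measure $f_i\otimes f_j$ on $\R^6$.

Let $u_i(t)$ be the periodic primitive of $(e_i/m_i)E$ with mean zero. Set
\[
u=u_1-u_2,\quad \Sigma=\int_0^1u\otimes u\,dt,\quad \si^2=\operatorname{tr}\Sigma>0,\quad
\frac1\mu=\frac1{m_1}+\frac1{m_2},\quad c_V=\frac32\sum_{i\in\CS}n_i .
\]
The field term disappears for $g_i(t,y)=f_i(t,y+u_i(t))$. The temperature $T(t)$ is defined in these oscillating frames by
\[
c_VT=\sum_{i\in\CS}\frac{n_im_i}2\int|y|^2g_i\,dy .
\]

\subsection{Entropy, dissipation and weak solutions}
Let
\[
S=-\sum_{i\in\CS}n_i\int f_i\log f_i\,dv,\qquad
M_{i,\theta}(v)=\Big(\frac{m_i}{2\pi\theta}\Big)^{3/2}e^{-m_i|v|^2/2\theta}.
\]
The entropy of $(M_{i,\theta})_{i\in\CS}$ is $c_V\log\theta+s_*$ for a constant $s_*$. We define a second temperature $\Th(t)$ by $S=c_V\log\Th+s_*$. Then
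\begin{equation}\label{relent}
\sum_{i\in\CS}n_i\int g_i\log\frac{g_i}{M_{i,T}}\,dy=c_V\log\frac T\Th\geq0 .
\end{equation}

Consider the divergence-free vector fields $X_{ij}=z\times\na_{ij}$ on $\R^6$. If
\begin{equation}\label{defR}
X_{ij}F_{ij}=|z|^{3/2}R_{ij}F_{ij}
\end{equation}
in the sense of distributions for some $R_{ij}\in L^2(F_{ij})$, we set $D_{ij}=\int|R_{ij}|^2dF_{ij}$. Otherwise $D_{ij}=\infty$. For smooth positive densities, $D=\sum_{\CP}\ga_{ij}D_{ij}$ is the usual entropy production.

\begin{definition}
Let $f_{0,i}$, $i\in\CS$, be probability densities such that $\int(|v|^2+|\log f_{0,i}|)f_{0,i}\,dv<\infty$. A \emph{weak solution} is a narrowly continuous family of probability densities $(f_i(t))_{t\ge0}$ with these data and with $T$ locally bounded, which has the following properties.
\begin{itemize}
\item[(i)] \eqref{defR} holds for a.e.\ $t$ with $R_{ij}$ measurable in $(t,v,v_*)$. For $s=0$ and for all $s$ in a set $\CG$ of full measure, on which $D<\infty$,
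\begin{equation}\label{EI}
S(t)\geq S(s)+\int_s^tD\,dt'\qquad\text{for all }t\geq s.
\end{equation}
\item[(ii)] For $\psi_i\in C_c^\infty(\R\times\R^3)$, $i\in\CS$, in the sense of distributions in time,
\begin{equation}\label{WF}
\sum_{i\in\CS}n_i\Big\{\frac d{dt}\int\psi_ig_i-\int\pa_t\psi_i\,g_i\Big\}
=-\sum_{\CP}\ga_{ij}\int\frac{z\times p_{ij}}{|z|^{3/2}}\cdot R_{ij}\,dF_{ij},
\end{equation}
where $p_{ij}=m_i^{-1}\na\psi_i(t,v-u_i)-m_j^{-1}\na\psi_j(t,v_*-u_j)$.
\item[(iii)] In the case of \eqref{LL}, for all $K,t>0$,
\begin{equation}\label{TR}
\int(f(t)-2K)_+\,dv\leq\int(f_0-K)_+\,dv+16\pi\eps Kt .
\end{equation}
\end{itemize}
\end{definition}

These are Villani's H-solutions \cite{Vi}, with the entropy inequality required from almost every time. The right-hand side of \eqref{WF} is locally integrable by Lemma \ref{lem.hardy}. Condition (iii) is a weak form of the truncated entropy inequality of \cite{GGIV}. We use it only once, for times $t\ll Z$.

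\subsection{Main results}
Put
\[
\ka=\frac23\sqrt{\frac{2\mu}\pi}\,\ga_{12}\si^2,\qquad
\Lambda(w)=\frac{5\,e^{-|w|^5/w_0^5}}{4\pi\Gamma(3/5)w_0^3},\qquad w_0^5=\frac{50}3\si^2 .
\]

\begin{theorem}\label{thm1}
For all data of finite energy and entropy, the system \eqref{LS}, and the equation \eqref{LL} with any $\eps\in(0,1]$, have a global weak solution. Every weak solution satisfies, as $t\to\infty$,
\begin{equation}\label{main}
\frac{T(t)^{5/2}}t\to\frac{5\ka}{2c_V},\qquad
\sum_{i\in\CS}\int g_i(t)\log\frac{g_i(t)}{M_{i,T(t)}}\,dy\to0 .
\end{equation}
In particular $\|f_i(t)-M_{i,T(t)}\|_{L^1}\to0$ for $i\in\CS$.
\end{theorem}

\begin{theorem}\label{thm2}
Fix $E$ and $f_0$. Let $f^k$ be weak solutions of \eqref{LL} with $\eps=\eps_k\in(0,1]$, let $T^k$ be their temperatures, and let $t_k\to\infty$.
\begin{itemize}
\item[(a)] If $\eps_kt_k^{2/5}\to0$, then $t_k^{3/5}f^k(t_k,t_k^{1/5}\,\cdot)\to\Lambda$ in the quadratic Wasserstein distance, and
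\[
\frac{T^k(t_k)^{5/2}}{t_k}\to\frac{w_0^5}{(3\Gamma(3/5))^{5/2}} .
\]
\item[(b)] If $\eps_kt_k^{2/5}\to\infty$, then \eqref{main} holds along the sequence $f^k(t_k)$.
\end{itemize}
\end{theorem}

\begin{remark}
We add some comments on these statements.
\begin{itemize}
\item[(a)] Nothing is assumed small. The amplitude, frequency and polarization of the field are arbitrary, as is the mass ratio, and no moment beyond the energy is needed.

\item[(b)] The quantity $1/(\eps t^{2/5})$ is comparable to Langdon's parameter $Z\si^2/T$. Thus the change of regime takes place exactly where this parameter is of order one, that is, at $t\sim Z^{5/2}$.

\item[(c)] The limits of $T^{5/2}/t$ in parts (a) and (b) of Theorem \ref{thm2} have the ratio
\[
15\sqrt{\pi/2}\,(3\Gamma(3/5))^{-5/2}\approx0.446 .
\]
This is the reduction of absorption by about one half that Langdon predicted.

\item[(d)] We do not obtain rates of convergence, and we do not describe the crossover $t\sim Z^{5/2}$. Spatial dependence and the variation of the Coulomb logarithm are outside the models.
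\end{itemize}
\end{remark}

We now describe the related work. The absorption rate $\ka T^{-3/2}$ of a Maxwellian plasma goes back to Dawson and Oberman \cite{DO} and Silin \cite{Si}. Langdon \cite{La} argued that for large $Z$ the electrons do not stay Maxwellian, and found the profile $\Lambda$ by formal averaging. His analysis was extended in \cite{Ba,JL}, and the flattened distributions have been measured \cite{Mi}. The formulas in both theorems are therefore known in physics. We are not aware of a proof of either of them, even for data near a Maxwellian.

Without a field, weak solutions of the homogeneous Landau-Coulomb equation were constructed by Villani \cite{Vi}. Desvillettes \cite{De} showed that the entropy production controls a weighted Fisher information, and convergence to equilibrium under moment assumptions was proved in \cite{CDH}. Guillen and Silvestre \cite{GS} excluded blow-up for one species by showing that the Fisher information decreases. For extensions to mixtures see \cite{JWY,Zh}. That monotonicity can fail for mixtures with Coulomb interaction \cite{JWY}, which is one reason to work with weak solutions here.

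The closest rigorous result is due to He, H\"ofer, Ji and Winter \cite{HHJW}. They study \eqref{LL} with $\eps=1$ on the torus, for a large constant field and data near a Maxwellian. In that case the electrons run away from the ions, and the temperature grows logarithmically. In an alternating field the electrons stay near the ions, so the singular friction between them is the leading effect at all times.

\subsection{Difficulties and strategy}
There are three obstacles:
\begin{itemize}
\item there is no equilibrium, and the known lower bounds for $D$ degenerate when $T/\Th$ is large;
\item the heating is the small time average of a singular, oscillating friction force;
\item electron-electron collisions, which are the only source of radial smoothing at a fixed time, are weak when $Z$ is large.
\end{itemize}

Let $P$ be the energy absorbed in one period and $\bar D$ the entropy produced in it. For a Maxwellian of high temperature $\theta$ one has $P\approx\theta\bar D\approx\ka\theta^{-3/2}$. For a general solution with $\eps T$ large we show that either $P\ll T\bar D$, or, up to factors close to one,
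\[
P^2\leq\ka\Th^{-1/2}\bar D,\qquad \bar D\geq\ka\Th^{-5/2}.
\]
These two inequalities say that $T$ grows no faster than $\Th$. Since $\Th\le T$, the two temperatures must agree asymptotically, and both inequalities become equalities. Closing a Cauchy-Schwarz inequality by a matching lower bound in this way is in the spirit of Sandier and Serfaty \cite{SS}. The compactness needed for the two inequalities comes from the field. A state with small dissipation is nearly radial about a moving center, so it must be spread out.

When $\eps t^{2/5}$ is small we average the equation with perturbed test functions, cf.\ \cite{Ev}. The a priori bound $\int_0^tD\lesssim\log t$ would lose a logarithm in the range of validity. We remove this loss by a bootstrap in which closeness to $\Lambda$ gives a lower bound on the entropy.

Section \ref{sec2} collects functional inequalities and the energy balance. Section \ref{sec3} studies one period of the field. Section \ref{sec4} contains the estimates for large time and the construction of solutions, and ends with the proofs of the theorems.

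\subsection{Notations}
We write $A\lesssim B$ for $A\le CB$. Unless stated otherwise, constants depend only on $E$, the initial data and the parameters in \eqref{LS}. They never depend on $\eps$ or on the choice of solution. We set $\lag v\rag=(1+|v|^2)^{1/2}$ and $\hat v=v/|v|$. The ball of radius $r$ about the origin is $B_r$, and $W_1$, $W_2$ are the Wasserstein distances. We fix a smooth radial cutoff $0\le\zeta\le1$, equal to $1$ on $B_1$ and supported in $B_2$. We use freely that $S$ is upper semicontinuous under narrow convergence with bounded second moments. Finally, $h(t)$ is the law of $z$ under $F_{12}(t)$, and
\[
I(t)=\max_{i\in\CS}\sup_{w\in\R^3}\int\frac{f_i(t,v)}{|v-w|}\,dv .
\]

\section{Preliminary}\label{sec2}

\subsection{Integration by parts}
The fields $X_{ij}$ annihilate $|z|$ and the center-of-mass velocity. Using cutoffs that depend only on these, \eqref{defR} gives
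\begin{equation}\label{ibp}
\int X_{ij}\psi\,dF_{ij}=-\int|z|^{3/2}\psi R_{ij}\,dF_{ij}
\end{equation}
for every $\psi\in C^1$ for which both integrands are integrable. The same holds, with scalar products, for vector-valued $\psi$. If $p$ is a vector field such that $z\times p/|z|^3$ is $C^1$, then $X_{ij}\cdot(z\times p/|z|^3)=\na_{ij}\cdot(ap)$. Hence, provided the integrals exist,
\begin{equation}\label{dual}
\Big|\int\na_{ij}\cdot(ap)\,dF_{ij}\Big|\leq D_{ij}^{1/2}\Big(\int p\cdot ap\,dF_{ij}\Big)^{1/2}.
\end{equation}
Note that $az=0$ and $\dv a=-2z/|z|^3$, and that $\na_{12}=\mu^{-1}\na_z$ on functions of $z$.

Let $\Sigma_0=\Sigma-\frac13\si^2\Id$ and let $m(z)$ be smooth and radial. For $p=|z|^3m\Sigma_0z$ we have $\dv(ap)=-3m\,z\cdot\Sigma_0z$. Therefore
\begin{equation}\label{aniso}
\Big|\int m\,z\cdot\Sigma_0z\,dh\Big|\lesssim D^{1/2}\Big(\int|z|^7m^2\,dh\Big)^{1/2}.
\end{equation}

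\subsection{Basic estimates on the dissipation}
By \eqref{relent} and \eqref{EI} we have $T(t)\geq\Th(t)\geq\Th(0)>0$. In particular the second moments of $f_1$ and $f_2$ are $O(T)$.

\begin{lemma}\label{lem.hardy}
Let $N(r)=\inf_w\max_{j=1,2}f_j(\{|v-w|\geq4r\})$ and $L=\log(e^2+T)$. Then for a.e.\ $t$ and all $r>0$,
\begin{align}
N(r)\,I&\lesssim r^{-1}+T^{1/4}(D/\eps)^{1/2},\label{hardy}\\
I&\lesssim L\big(1+T^{1/4}(D/\eps)^{1/2}\big).\label{hardy2}
\end{align}
\end{lemma}

\begin{proof}
Fix $i\in\CS$, $j\in\{1,2\}$ and $w$. Let $0\le\chi(v_*)\le1$ vanish for $|v_*-w|\leq3r$ and equal $1$ for $|v_*-w|\geq4r$, with $|\na\chi|\lesssim1/r$. Put
\[
\rho=(\de^2+|v-w|^2)^{1/2},\qquad p=|z|\,\zeta\Big(\frac{v-w}r\Big)\frac{v-w}\rho\,\chi(v_*).
\]
On the support of $p$ we have $|z|\geq r$. The matrix $\Pi=|z|a$ is a projection of rank two, so $\Pi:\na((v-w)/\rho)\geq1/\rho$. All other terms in $\na_{ij}\cdot(ap)$ are $O(1/r)$, and $p\cdot ap\leq|z|$. Apply \eqref{dual}, let $\de\to0$, and add the trivial bound on $|v-w|\geq r$. This gives
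\[
\int\chi\,df_j\int\frac{f_i\,dv}{|v-w|}\lesssim\frac1r+D_{ij}^{1/2}T^{1/4}.
\]
Since $D_{ij}\lesssim D/\eps$, \eqref{hardy} follows.

Next let $B$ be a ball with $|B|\leq1$, and let $N_j$ be the mass of $f_j$ outside $B$. Uniform and Gaussian densities maximize the entropy of the inner and outer parts, so
\[
-\int f_j\log f_j\leq C+(1-N_j)\log|B|+\tfrac32N_jL,\qquad j\in\CS .
\]
If $N_j\leq1/L$ for all $j\in\CS$, then $S(0)\leq S\leq C+\frac13c_V\log|B|$. This is false when $B$ is small. Hence $N(r_1)\geq1/L$ for a fixed $r_1>0$, which proves \eqref{hardy2}.
\end{proof}

The next lemma is a variant of the estimate of Desvillettes \cite{De}. His hypothesis of bounded entropy is replaced by a lower bound on the mass of three balls.

\begin{lemma}\label{lem.three}
Let $B^1,B^2,B^3$ be open balls such that no line meets all three closed concentric balls of twice the radius. Let $i\in\CS$. Suppose that $f_i(B^l)\geq1/K$ for each $l$, and that $f_1,f_2$ have second moments at most $K$. Then, with constants depending on $K$ and the balls,
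\begin{equation}\label{entb}
\int f_i\log f_i\leq C+\tfrac32\log(1+D_{ii}).
\end{equation}
If $i=1$, then also
\begin{equation}\label{ui}
\int_{|z|<\eta}|z|^{-1}dF_{12}\lesssim\eta^{2/5}(1+I+D_{11}),\qquad0<\eta<1 .
\end{equation}
Moreover, $\int f_i\log f_i$ converges to the value at the limit along any narrowly convergent sequence which satisfies these assumptions uniformly and has $D_{ii}$ bounded.
\end{lemma}

\begin{proof}
Write $f=f_i$. Let $\chi_l\geq0$ be smooth, equal to $1$ on $B^l$ and supported in the doubled ball. Let $b_l$ be the barycenter of $\chi_lf$. Taking $\psi=\varphi(v)\chi_l(v_*)$ in \eqref{ibp} gives $(v-b_l)\times\na f=fY_l$ in the sense of distributions, where
\[
|Y_l(v)|\lesssim\lag v\rag+\lag v\rag^{3/2}\Big(\int|R_{ii}(v,v_*)|^2f(v_*)\,dv_*\Big)^{1/2}.
\]
Thus $(b_l-b_1)\times\na f=f(Y_1-Y_l)$. The vectors $b_2-b_1$ and $b_3-b_1$ are uniformly independent, so $|\na f|\lesssim f\sum_l|Y_l|$. Together with Sobolev's inequality this gives
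\begin{equation}\label{fisher}
\int\lag v\rag^{-3}|\na\sqrt f|^2\lesssim1+D_{ii},\qquad \int\lag v\rag^{-9}f^3\lesssim(1+D_{ii})^3 .
\end{equation}

For a set $\Omega$ of mass $N=f(\Omega)$, Jensen's inequality yields
\[
\int_\Omega f\log f\leq\frac N2\log\Big(\frac1N\int\lag v\rag^{-9}f^3\Big)+\frac92\int_\Omega f\log\lag v\rag .
\]
The choice $\Omega=\R^3$ proves \eqref{entb}. The choice $\Omega=\{|v|>\rho\}$, together with $f\log f\geq-|v|f-e^{-|v|}$, shows that the tails of $\int f\log f$ are uniformly small when $D_{ii}$ is bounded. On balls, \eqref{fisher} gives compactness of $\sqrt f$ in $L^4$. This proves the last assertion.

Finally, split the integral in \eqref{ui} at $|v_*|=\rho\geq1$. The outer part is $O(\rho^{-2}I)$. By H\"older's inequality and \eqref{fisher}, the inner part is $O(\rho^3\eta(1+D_{11}))$. Take $\rho=\eta^{-1/5}$.
\end{proof}

\begin{lemma}\label{lem.rigid}
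Let $f_1,f_2$ be probability measures with finite second moments, and suppose that $X_{ij}F_{ij}=0$ for $(i,j)\in\CP$. Then $f_1$ and $f_2$ have the same mean $V$. Moreover there is $\theta\geq0$ with $f_i=M_{i,\theta}(\cdot-V)$ for $i\in\CS$, where $M_{i,0}=\de_0$.
\end{lemma}

\begin{proof}
Taking $\psi=e\cdot v$ in \eqref{ibp} for the pair $(1,2)$, with $e\in\R^3$ arbitrary, shows that the means agree. We translate so that $V=0$. Let $\mathsf C$ be the covariance matrix of $f_1$. For the pair $(i,1)$ and $\psi=(e\cdot v_*)\exp(-\mathrm i\xi\cdot v)$ we obtain, for the Fourier transform of $f_i$,
\[
m_1(\mathsf Ce\times\xi)\widehat{f_i}(\xi)=m_i\na\widehat{f_i}(\xi)\times e .
\]
Multiplying by $e$ and taking $\xi$ near $0$ gives $e\times\mathsf Ce=0$ for all $e$. Hence $m_1\mathsf C=\theta\Id$. The identity then reduces to $m_i\na\widehat{f_i}+\theta\xi\widehat{f_i}=0$, which proves the lemma.
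\end{proof}

\subsection{Energy balance}
For a unit interval $J=[t,t+1]$ define
\[
D_J=\int_JD,\quad I_J=\int_JI,\quad \Phi_J=(D_JI_J)^{1/2},\quad
A_J=\ga_{12}\int_J\int u\cdot a(z)u\,dh\,ds .
\]
Note that $A_J\lesssim I_J$.

\begin{lemma}\label{lem.en}
For $s,t\geq0$,
\begin{equation}\label{crude}
|\sqrt{T(t)}-\sqrt{T(s)}|\lesssim1+|t-s|,\qquad \int_0^tD\lesssim\log(2+t).
\end{equation}
For $s,s'\in J=[t,t+1]$ and $i\in\CS$,
\begin{equation}\label{flux}
W_1(g_i(s),g_i(s'))\lesssim\Phi_J,\qquad c_V|T(t+1)-T(t)|\leq(D_JA_J)^{1/2}\lesssim\Phi_J .
\end{equation}
\end{lemma}

\begin{proof}
We have $\int(\lag v\rag^2+\lag v_*\rag^2)|z|^{-1}dF_{ij}\lesssim(1+I)T$, and $I$ is locally integrable by \eqref{hardy2}. By dominated convergence, \eqref{WF} therefore extends to functions that are smooth in $y$, Lipschitz in time, and satisfy $|\na\psi_i|+|\pa_t\psi_i|\lesssim\lag y\rag$.

For $\psi_i=\frac12m_i|y+u_i|^2$ we get $p_{ij}=z$, so the collision terms vanish. The kinetic energy $\mathcal E$ in the fixed frame thus satisfies $|\mathcal E'|\lesssim\sqrt{\mathcal E}$. Since $|\sqrt{\mathcal E}-\sqrt{c_VT}|\lesssim1$, this gives the first bound in \eqref{crude}. The second follows from $\int_0^tD\leq c_V\log(T(t)/\Th(0))$.

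Lipschitz test functions give the first bound in \eqref{flux}. For $\psi_i=\frac12m_i|y|^2$ we get $p_{ii}=z$ and $p_{12}=z-u$, whence
\[
c_VT'=\ga_{12}\int|z|^{-3/2}(z\times u)\cdot R_{12}\,dF_{12}.
\]
The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\section{Analysis over one period}\label{sec3}

In this section $J=[t,t+1]$ and $T=T(t)$. By \eqref{crude} and the lower bound on the temperature, $T(s)$ is comparable to $T$ for $s\in J$. The first lemma is where the oscillation of the field is used.

\begin{lemma}\label{lem.field}
Let $Y_r(z)=z/\rho^3$, where $\rho=(r^2+|z|^2)^{1/2}$. For $r\geq1$ and $s\in J$,
\begin{gather}
\frac{2\ga_{12}}\mu\Big|\int\Sigma:\na Y_r\,dh(s)\Big|\leq(D_JA_J)^{1/2}+C(\Phi_Jr^{-3}+r^{-4}),\label{key}\\
h(s,B_r)\lesssim r^3\Phi_J+r^{-1}.\label{spread}
\end{gather}
\end{lemma}

\begin{proof}
Take $p=|z|^3\rho^{-3}u(s')$ in \eqref{dual}. Then $\na_{12}\cdot(ap)=-2\mu^{-1}u\cdot Y_r$ and $p\cdot ap\leq u\cdot au$. Integration over $s'\in J$ gives
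\[
\frac{2\ga_{12}}\mu\Big|\int_J\int u(s')\cdot Y_r\,dh(s')\,ds'\Big|\leq(D_JA_J)^{1/2}.
\]
By \eqref{flux}, $h(s')$ is within $W_1$-distance $C\Phi_J$ of the translate of $h(s)$ by $u(s')-u(s)$. We have $|\na Y_r|\lesssim r^{-3}$ and $|\na^2Y_r|\lesssim r^{-4}$. Since $u$ has mean zero,
\[
\int_Ju(s')\cdot Y_r\big(z+u(s')-u(s)\big)\,ds'=\Sigma:\na Y_r(z)+O(r^{-4}).
\]
This proves \eqref{key}.

Next we compute
\[
\Sigma:\na Y_r=\si^2r^2\rho^{-5}-3\rho^{-5}z\cdot\Sigma_0z .
\]
We integrate \eqref{key} over $s\in J$ and bound the second term by \eqref{aniso}, using $|z|^7\rho^{-10}\leq|z|^{-1}$. The result is
\[
\int_J\int r^2\rho^{-5}\,dh(s)\,ds\lesssim\Phi_J+r^{-4}.
\]
The integrand has Lipschitz constant $O(r^{-4})$, and $W_1(h(s),h(s'))\lesssim1+\Phi_J$. So the same bound holds at each $s\in J$. Since $r^2\rho^{-5}\gtrsim r^{-3}$ on $B_r$, \eqref{spread} follows.
\end{proof}

\begin{lemma}\label{lem.nash}
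With $x=T^{5/2}D_J$, it holds that
\begin{equation}\label{nash}
1\lesssim T^{3/2}\Phi_J\lesssim x^{3/5}+(\eps T)^{-2/3}x .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{spread} there are $r_0\ge1$ and $c_0>0$ such that $h(s,B_r)\leq\frac12$ on $J$ whenever $r\geq r_0$ and $r^3\Phi_J\leq c_0$. By Chebyshev's inequality, $h(s,B_r)>\frac12$ for $r=C\sqrt T\geq r_0$. This gives the lower bound. The upper bound is equivalent to
\begin{equation}\label{nash2}
\Phi_J\lesssim D_J^{3/5}+T^{1/3}\eps^{-2/3}D_J .
\end{equation}

Suppose first that $\Phi_J\leq c_0r_0^{-3}$, and take $r=(c_0/\Phi_J)^{1/3}$. Then $N(r/8)\geq\frac14$ on $J$, because otherwise $h(s,B_r)>\frac9{16}$. By \eqref{hardy},
\[
\Phi_J^2=D_JI_J\lesssim D_J\Phi_J^{1/3}+T^{1/4}\eps^{-1/2}D_J^{3/2}.
\]
Hence $\Phi_J\lesssim D_J^{3/5}+(D_J^{3/5})^{5/8}(T^{1/3}\eps^{-2/3}D_J)^{3/8}$, and \eqref{nash2} follows.

In the remaining case $\Phi_J\gtrsim1$, and \eqref{hardy2} gives $\Phi_J^2\lesssim LD_J+LT^{1/4}\eps^{-1/2}D_J^{3/2}$. So either $\Phi_J\lesssim\Phi_J^2\lesssim LD_J$, or $\Phi_J\lesssim\Phi_J^{4/3}\lesssim L^{2/3}T^{1/6}\eps^{-1/3}D_J$. Both imply \eqref{nash2}, since $L\lesssim T^{1/4}$.
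\end{proof}

The sharp constant appears on the periods with small dissipation.

\begin{lemma}\label{lem.sharp}
Consider a sequence of weak solutions and intervals $J$ along which $\eps T\to\infty$ and $T^{5/2}D_J$ is bounded. Write $\Th_+=\Th(t+1)$. Then
\[
\Th_+^{1/2}A_J\to\ka,\qquad \liminf\Th_+^{5/2}D_J\geq\ka .
\]
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. Put $\la=\sqrt T$. By \eqref{nash}, $x$ is also bounded below. Hence $\Phi_J\lesssim\la^{-3}$ and $I_J=\Phi_J^2/D_J\lesssim\la^{-1}$.

\medskip
\noindent{\bf Step 1.} We mark by a tilde the quantities associated with $\tilde f_j(s,w)=\la^3f_j(s,\la w)$. The second moments of $\tilde f_j$ are bounded. Also $\tilde I=\la I$ and $\tilde D_{ij}=\la^3D_{ij}$, so
\[
\int_J\tilde I\lesssim1,\qquad \int_J\tilde D_{ij}\lesssim(\eps T)^{-1}\to0 .
\]
Choose $s\in J\cap\CG$ with $\tilde D_{ij}(s)\to0$ for all pairs. By Lemma \ref{lem.rigid}, along a subsequence $\tilde f_i(s)\to M_{i,\theta}(\cdot-V)$ for $i\in\CS$, with $V=0$ in the case of \eqref{LL}. By \eqref{flux}, the same narrow limit holds uniformly on $J$. We have $\theta>0$, since otherwise $\inf_J\tilde I\to\infty$. Thus $\tilde h$ tends, uniformly on $J$, to the centered Gaussian $h_\infty$ with covariance $(\theta/\mu)\Id$.

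Lemma \ref{lem.three} now applies on all of $J$. At time $s$ it gives $\Th(s)/\la^2\to\theta$. By \eqref{EI} we have $\Th_+\geq\Th(s)$, while upper semicontinuity gives $\limsup\Th_+/\la^2\leq\theta$. Hence $\Th_+/\la^2\to\theta$.

\medskip
\noindent{\bf Step 2.} The bound \eqref{ui} controls the singularity of $a$, and $\int a\,dh_\infty=\frac23\sqrt{2\mu/\pi\theta}\,\Id$. Therefore
\[
\la A_J=\ga_{12}\int_J\int u\cdot au\,d\tilde h\,ds'\to\ka\theta^{-1/2}.
\]
This is the first assertion.

Next multiply \eqref{key} by $\la^3$ and take $r=\de\la$ with $\de>0$ fixed. The error terms tend to zero. Since $h_\infty$ is radial, we obtain
\[
\frac{2\ga_{12}\si^2}{3\mu}\int\dv Y_\de\,dh_\infty\leq\big(\ka\theta^{-1/2}\liminf\la^5D_J\big)^{1/2}.
\]
As $\de\to0$, $\dv Y_\de$ tends to $4\pi$ times the Dirac mass. So the left-hand side tends to
\[
\frac{8\pi\ga_{12}\si^2}{3\mu}\Big(\frac\mu{2\pi\theta}\Big)^{3/2}=\ka\theta^{-3/2}.
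\]
Thus $\liminf\la^5D_J\geq\ka\theta^{-5/2}$, which is the second assertion.
\end{proof}

\begin{theorem}\label{thm.alt}
For every $\eta\in(0,\frac14)$ there is $K_\eta\geq1$ with the following property. If $\eps T\geq K_\eta$, then $P=c_V(T(t+1)-T(t))$ satisfies either
\begin{equation}\label{alt1}
|P|\leq\eta TD_J,\qquad D_J\geq\ka T^{-5/2},
\end{equation}
or
\begin{equation}\label{alt2}
P^2\leq(1+\eta)\ka\Th_+^{-1/2}D_J,\qquad \frac{\ka\Th_+^{-5/2}}{1+\eta}\leq D_J\leq c_V\eta .
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{flux} and \eqref{nash}, $|P|\lesssim TD_J(x^{-2/5}+(\eps T)^{-2/3})$. Hence there is $x_\eta$ such that \eqref{alt1} holds whenever $x\geq x_\eta$ and $\eps T$ is large. If $x\leq x_\eta$ and $\eps T$ is large enough, then \eqref{alt2} follows from \eqref{flux} and Lemma \ref{lem.sharp}, by contradiction.
\end{proof}

\section{Global estimates}\label{sec4}

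\subsection{The Maxwellian regime}
We first iterate Theorem \ref{thm.alt}, keeping track of the dependence on $\eps$.

\begin{lemma}\label{lem.max}
Suppose that, for some $b\in(0,1]$ and some $t_*\leq b^{-1}\eps^{-5/2}$,
\begin{equation}\label{hyp}
\eps T(t_*)\leq1/b,\qquad \eps\Th(t)\geq b\quad\text{for all }t\geq t_* .
\end{equation}
Then $T/\Th\to1$ and $T^{5/2}/t\to5\ka/2c_V$ as $\eps^{5/2}t\to\infty$. For fixed $b$, the convergence is uniform in $\eps$ and in the solution.
\end{lemma}

\begin{proof}
Choose $s_0\in[t_*,t_*+1]$ such that all the times $s_k=s_0+k$ belong to $\CG$. Write $T_k=T(s_k)$, $\Th_k=\Th(s_k)$ and $D_k=D_{[s_k,s_{k+1}]}$. By \eqref{EI},
\begin{equation}\label{disc}
\Th_{k+1}\geq\Th_ke^{D_k/c_V}.
\end{equation}
Constants in this proof may depend on $b$. Fix a small $\eta>0$.

\medskip
\noindent{\bf Step 1.} Since $\eps T_k\geq b$, the bounds \eqref{nash} and \eqref{flux} give $D_k\gtrsim T_k^{-5/2}$ and $T_{k+1}\leq T_k(1+CD_k)$. With \eqref{disc} and \eqref{hyp} it follows that $\eps T_k\lesssim(\eps\Th_k)^C$. Consequently, as long as $\eps\Th_k<K$, we have $D_k\geq\eps^{5/2}/C_K$. Let $k(K)$ be the first index with $\eps\Th_k\geq K$. Then \eqref{disc} and \eqref{crude} yield
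\begin{equation}\label{first}
k(K)\leq C_K\eps^{-5/2},\qquad \eps T_{k(K)}\leq C_K .
\end{equation}

\medskip
\noindent{\bf Step 2.} Let $k\geq k_0=k(K_\eta)$, so that Theorem \ref{thm.alt} applies. In the case \eqref{alt1}, \eqref{disc} gives
\[
T_{k+1}\leq T_k(\Th_{k+1}/\Th_k)^\eta .
\]
In the case \eqref{alt2} we use \eqref{disc} and $1-e^{-y}\geq y/(1+y)$ to get
\[
T_{k+1}-T_k\leq(1+\eta)\Th_{k+1}D_k/c_V\leq(1+\eta)^2(\Th_{k+1}-\Th_k).
\]
By induction,
\[
T_k\leq(1+\eta)^2\Th_k+T_{k_0}(\Th_k/\Th_{k_0})^\eta,\qquad k\geq k_0 .
\]
By \eqref{first}, the last term is at most $C_\eta\eps^{-1}(\eps\Th_k)^\eta$. Choose $K'\geq K_\eta$ large in terms of $\eta$, and put $k_1=k(K')$. Using also \eqref{crude}, we obtain
\begin{equation}\label{close}
\Th_k\leq T_k\leq(1+3\eta)\Th_k,\qquad \sup_{[s_k,s_{k+1}]}T\leq(1+\eta)T_k,\qquad k\geq k_1 .
\end{equation}

\medskip
\noindent{\bf Step 3.} Let $k\geq k_1$. In both cases of Theorem \ref{thm.alt}, \eqref{close} gives $D_k\geq(1-C\eta)\ka\Th_k^{-5/2}$. By \eqref{disc},
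\[
\Th_{k+1}^{5/2}-\Th_k^{5/2}\geq(1-C\eta)\frac{5\ka}{2c_V}.
\]
In both cases we also have, by the arithmetic-geometric mean inequality in the second case,
\[
2c_V(T_{k+1}-T_k)\leq\Th_kD_k+(1+\eta)\ka\Th_k^{-3/2}.
\]
By \eqref{disc}, $\Th_kD_k\leq c_V(\Th_{k+1}-\Th_k)$. So $U_k=2T_k-\Th_k$ satisfies $U_{k+1}-U_k\leq(1+\eta)\ka\Th_k^{-3/2}/c_V$. Since $U_k$ and $U_{k+1}$ equal $(1+O(\eta))\Th_k$, we find
\[
U_{k+1}^{5/2}-U_k^{5/2}\leq(1+C\eta)\frac{5\ka}{2c_V}.
\]
Now sum both inequalities over $k$, and use $\Th_k\leq T_k\leq U_k$ and \eqref{first}. This gives
\[
\Big|T_k^{5/2}-\frac{5\ka}{2c_V}k\Big|\leq C\eta k+C_\eta\eps^{-5/2}.
\]
For $t\in[s_k,s_{k+1}]$ we have $\Th_k\leq\Th(t)\leq T(t)\leq(1+C\eta)\Th_k$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The Langdon regime}
In this subsection and the next we consider \eqref{LL} and write $g=g_1$. The effect of electron-electron collisions up to time $t$ is measured by
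\[
\CR(t)=\eps^{1/2}t^{-3/10}\int_0^tD^{1/2}\,ds .
\]

\begin{lemma}\label{lem.lang}
Consider a sequence of weak solutions, with arbitrary $\eps\in(0,1]$, and of times $t\to\infty$, along which $\CR(t)\to0$. Let $\la=t^{1/5}$. Then $\la^3f(t,\la\,\cdot)\to\Lambda$ in $W_2$.
\end{lemma}

\begin{proof}
We claim that the mass near the origin decays on average:
\begin{equation}\label{local}
\frac1t\int_0^t\int\frac{f(s,v)}{\lag v\rag}\,dv\,ds\to0 .
\end{equation}
This is proved after the lemma. For $\tau\in[0,1]$ let $G(\tau)$ be the law of $y/\la$ under $g(\tau t)$, and put $\CT=\la^{-2}\sup_{s\leq t}T(s)$.

Let $\rho_0=1+2\sup|u|$. If $\na\psi=0$ on $B_{\rho_0}$, then by \eqref{ibp} the electron-ion term in \eqref{WF} equals $\int(\CL_s\psi)g$, where
\[
\CL_s\psi=\dv\big(a(y+u(s))\na\psi\big).
\]
If $|\na^2\psi|\lesssim\la^{-2}$, then $|p_{11}|\lesssim\la^{-2}|z|$. The integral of the electron-electron term over any part of $[0,t]$ is then bounded by
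\begin{equation}\label{ee}
C\int_0^t(\eps D)^{1/2}\la^{-2}T^{1/4}\,ds\lesssim\CR(t)\CT^{1/4}.
\end{equation}

\medskip
\noindent{\bf Step 1.} We derive the averaged equation. On radial functions define
\[
\CA=\nu r^{-2}\pa_r(r^{-1}\pa_r),\qquad \nu=\tfrac23\si^2 .
\]
Let $\varphi(\tau,w)$ be a smooth function of $(\tau,|w|^5)$ such that $\pa_\tau\varphi$ is bounded and
\[
|\na^l\varphi|+|\na^l\pa_\tau\varphi|\lesssim|w|^{5-l}\lag w\rag^{-3},\qquad1\leq l\leq4 .
\]
Then $\CA\varphi$ is bounded. We show that, uniformly in $\tau\in[0,1]$,
\begin{equation}\label{avg}
\int\varphi(\tau)\,dG(\tau)-\int\varphi(0)\,dG(0)
=\int_0^\tau\!\!\int(\pa_\tau+\CA)\varphi\,dG\,d\tau'+o(1)(1+\CT^{1/4}).
\end{equation}

With $\tau=s/t$ and $r=|y|$, put
\[
\psi(s,y)=\varphi(\tau,0)+\big(1-\zeta(y/\rho_0)\big)\big(\varphi(\tau,y/\la)-\varphi(\tau,0)\big).
\]
This differs from $\varphi(\tau,y/\la)$ by $O(\la^{-5})$, and only on $B_{2\rho_0}$. Moreover $|\na^l\psi|\lesssim\la^{-5}r^{5-l}\lag y/\la\rag^{-3}$ for $1\le l\le4$. Write $H_1=r^{-1}\pa_r\psi$, $H_2=r^{-1}\pa_rH_1$ and $v=y+u$. Since $a(v)y=-a(v)u$, we have the exact formula
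\[
\CL_s\psi=H_2\,u\cdot a(v)u+2H_1\frac{u\cdot v}{|v|^3}.
\]
On the support of $\na\psi$ we have $r\geq2|u|$, and Taylor expansion in $u$ gives
\[
\CL_s\psi=\frac{2H_1}{r^2}u\cdot\hat y+\frac{H_2}r\big(|u|^2-(u\cdot\hat y)^2\big)
+\frac{2H_1}{r^3}\big(|u|^2-3(u\cdot\hat y)^2\big)+O\Big(\frac{\la^{-5}}{\lag y\rag}\Big).
\]
With $\tau$ frozen, the mean of the three explicit terms over a period is
\[
\CA\psi+q(r)\,\hat y\cdot\Sigma_0\hat y,\qquad q=-\frac{H_2}r-\frac{6H_1}{r^3}.
\]

Let $\Omega$ be the oscillating part of these terms, and let $\psi_1=-\int_0^s\Omega\,ds'$, again with $\tau$ frozen in the integral. Then $\psi_1$ vanishes on $B_{\rho_0}$, and $|\na^l\psi_1|\lesssim\la^{-5}r^{1-l}\lag y/\la\rag^{-3}$ for $l\leq2$. In particular $\psi_1$ and $\pa_\tau\psi_1$ are $O(\la^{-4})$, and $\CL_s\psi_1=O(\la^{-5}\lag y\rag^{-2})$. Also $|q|+r|q'|\lesssim\la^{-5}\lag y/\la\rag^{-3}$, so we may replace $y$ by $v$ in the term containing $q$. Altogether,
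\begin{multline*}
(\pa_s+\CL_s)(\psi+\psi_1)=\la^{-5}\big[(\pa_\tau+\CA)\varphi\big](\tau,y/\la)\\
+q(|v|)\,\hat v\cdot\Sigma_0\hat v+O(\la^{-5}\lag y\rag^{-1}+\la^{-9}).
\end{multline*}
We use $\psi+\psi_1$ in \eqref{WF}. The last term contributes $o(1)$ by \eqref{local}. By \eqref{aniso} and \eqref{crude}, the term containing $q$ contributes at most
\[
C\la^{-7/2}\int_0^tD^{1/2}\,ds\lesssim\la^{-1}(\log t)^{1/2}.
\]
Together with \eqref{ee}, this proves \eqref{avg}.

\medskip
\noindent{\bf Step 2.} We identify the law of $|w|$. Note that $G(0)\to\de_0$ in $W_2$. Let $\varphi_0\geq0$ be smooth and radial, zero on $B_{1/2}$ and equal to $|w|^2$ outside $B_1$. Taking $\varphi=\varphi_0$ in \eqref{avg} gives $\CT\lesssim1+\CT^{1/4}$, so $\CT$ is bounded. For $\varphi=K^2\varphi_0(w/K)$ we have $|\CA\varphi|\lesssim K^{-3}$. Hence
\[
\limsup\int_{|w|\geq K}|w|^2\,dG(1)\lesssim K^{-3},
\]
and $G(1)$ is relatively compact in $W_2$.

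For $p>0$, the function
\[
\varphi=\ell^{-3/5}\exp(-p|w|^5/\ell),\qquad \ell=1+25\nu p(1-\tau),
\]
solves $(\pa_\tau+\CA)\varphi=0$. Therefore
\[
\int e^{-p|w|^5}dG(1)\to(1+25\nu p)^{-3/5}=\int e^{-p|w|^5}\Lambda\,dw .
\]
So under any limit point of $G(1)$, the variable $|w|$ has the same law as under $\Lambda$. In particular there is no atom at the origin.

\medskip
\noindent{\bf Step 3.} It remains to see that the limit points are radial. Let $\varphi(w)=\chi(|w|)Y(\hat w)$, where $\chi\in C_c^\infty(0,\infty)$ and $Y$ is a spherical harmonic of degree $l\geq1$. For $t-K\la^3\leq s\leq t$ put
\[
\psi(s,y)=\exp\big(-l(l+1)(t-s)|y|^{-3}\big)\varphi(y/\la).
\]
Since $\dv(a(y)\na)=|y|^{-3}\Delta_{\mathbb S^2}$, we have $(\pa_s+\CL_s)\psi=O(\la^{-4})$ for fixed $K$. By \eqref{WF} and \eqref{ee},
\[
\limsup\Big|\int\varphi\,dG(1)\Big|\leq Ce^{-K/C},
\]
where $C$ depends on $\varphi$ but not on $K$. Let $K\to\infty$. We conclude that $G(1)\to\Lambda$. The shift by $u/\la$ is negligible, so the lemma is proved.
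\end{proof}

\begin{proof}[Proof of \eqref{local}]
Suppose that \eqref{local} fails. Then, along a subsequence, there are $\rho,\eta>0$ such that $\int_Jf(s,B_\rho)\,ds\geq\eta$ for at least $\eta t$ of the intervals $J=[m,m+1]\subset[0,t]$, $m\in\mathbb N$. We may assume that either $\eps t\to0$ or $\eps t$ is bounded below.

By \eqref{crude}, $\sum_JD_J\lesssim\log t$. In the second case, \eqref{hardy2} and $T\lesssim t^2$ give $\sum_JI_J\lesssim(t\log t)^{3/2}$, so $\sum_J\Phi_J=o(t)$. Hence among the above intervals we can choose one for which $D_J\to0$, and in the second case also $\Phi_J\to0$.

Translate this interval to $[0,1]$, and let $f_\infty(s)\,ds$ be a weak-$*$ limit of the solutions. It is a nonzero finite measure. By \eqref{defR} it is radial in $v$, and hence even.

In the second case the right-hand side of \eqref{WF} has integral $O(\Phi_J)$. Thus $\pa_sf_\infty+E\cdot\na f_\infty=0$ on $(0,1)\times\R^3$. In the first case this integral is $O(D_J^{1/2})$ for test functions supported away from $v=0$, because $|p_{11}|\lesssim\min(|z|,1)$. So the same equation holds for $v\neq0$. In that case \eqref{TR} also shows that $f_\infty$ is an integrable function.

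The term $\pa_sf_\infty$ is even in $v$ and the term $E\cdot\na f_\infty$ is odd, so they vanish separately. In both cases $f_\infty$ is therefore independent of time and invariant under translation along some vector $E(s)\neq0$. Having finite mass, it must be zero. This is a contradiction.
\end{proof}

\subsection{Bound of $\CR(t)$}
Write $\beta(t)=\eps t^{2/5}$.

\begin{lemma}\label{lem.boot}
There are $\beta_0,b>0$, independent of $\eps$, such that $\CR(t)\lesssim\beta(t)^{1/4}$ whenever $\beta(t)\leq\beta_0$. Moreover, every weak solution of \eqref{LL} satisfies the hypothesis of Lemma \ref{lem.max} with this $b$.
\end{lemma}

\begin{proof}
Fix three balls as in Lemma \ref{lem.three}. By Lemma \ref{lem.lang} and contradiction, there are $\de_0>0$, $t_0\geq1$ and $K$ with the following property. If $s\geq t_0$ and $\CR(s)\leq\de_0$, then $s^{3/5}f(s,s^{1/5}\,\cdot)$ satisfies the assumptions of Lemma \ref{lem.three}. The quantity $D_{11}$ of this rescaled density is at most $2sD(s)/\beta(s)$. For such $s$ we thus have $T(s)\lesssim s^{2/5}$ and, by \eqref{entb},
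\begin{equation}\label{two}
-C-\frac32\log\Big(1+\frac{2sD(s)}{\beta(s)}\Big)\leq S(s)-\frac35\log s\leq C .
\end{equation}

Assume that $\beta(t)\leq1$ and that $\CR\leq\de_0$ on $[t_0,t]$. The second condition is void if $t<t_0$. Put $d(s)=\int_{s/2}^sD$. For $4t_0\leq s\leq t$, choose $s'\in[s/4,s/2]\cap\CG$ with $s'D(s')\leq2d(s/2)$. By \eqref{EI} and \eqref{two},
\[
d(s)\leq S(s)-S(s')\leq C+\frac32\log\Big(1+\frac{Cd(s/2)}{\beta(s)}\Big)\leq C\beta(s)^{-1/2}+\frac12d(s/2).
\]
For $s\leq4t_0$ we have $d(s)\lesssim1$ by \eqref{crude}. Since $\beta(s/2)^{-1/2}=2^{1/5}\beta(s)^{-1/2}$, induction gives $d(s)\lesssim\beta(s)^{-1/2}$ for all $s\leq t$. Consequently
\[
\int_0^tD^{1/2}\leq\sum_{j\geq0}\big(2^{-j}t\,d(2^{-j}t)\big)^{1/2}\lesssim t^{1/2}\beta(t)^{-1/4},
\]
that is, $\CR(t)\leq C_1\beta(t)^{1/4}$. Choose $\beta_0\leq1$ with $C_1\beta_0^{1/4}\leq\de_0/2$. As $\CR$ is continuous, the assumption and the conclusion then hold for all $t$ with $\beta(t)\leq\beta_0$.

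Now let $t_*=(\beta_0/\eps)^{5/2}$. If $t_*\geq4t_0$, then $\eps T(t_*)\lesssim1$. For the time $s'$ chosen above with $s=t_*$ we have $s'D(s')\lesssim1$, so \eqref{two} gives $\Th(s')\gtrsim t_*^{2/5}\gtrsim1/\eps$. By \eqref{EI}, this lower bound persists for all later times, which proves \eqref{hyp}. If $t_*<4t_0$, then $\eps\gtrsim1$, and \eqref{hyp} holds with $t_*$ replaced by $0$.
\end{proof}

\subsection{Global existence}

\begin{lemma}\label{lem.ex}
For all data of finite energy and entropy there is a global weak solution.
\end{lemma}

\begin{proof}
Here $\eps$ is fixed and constants may depend on it. Let $\lag z\rag_\de=(\de^2+|z|^2)^{1/2}$. Replace $a$ by $a_\de=(|z|^2\Id-z\otimes z)\lag z\rag_\de^{-3}$, and add $\de\Delta f_i$ to the right-hand side of each equation. Take smooth positive data with Gaussian tails that converge to $f_{0,i}$ in $L^1$, in energy and in entropy. The equations are now uniformly parabolic. Their coefficients are bounded with all $v$-derivatives in terms of the mass, and are Lipschitz functions of $f_j\in L^1$. Picard iteration therefore gives a global, positive, rapidly decreasing solution $f^\de$, smooth in $v$.

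Define $R^\de_{ij}$ and $D^\de$ as in \eqref{defR}, with $\lag z\rag_\de$ in place of $|z|$. Then
\[
\frac d{dt}S^\de=D^\de+\de\sum_{i\in\CS}n_i\int\frac{|\na f_i^\de|^2}{f_i^\de},\qquad
\Big|\frac d{dt}\mathcal E^\de\Big|\lesssim\sqrt{\mathcal E^\de}+\de .
\]
So the energy, the entropy and the time integral of $\frac d{dt}S^\de$ are bounded on bounded intervals, uniformly in $\de$. The proof of \eqref{hardy2} uses the weight $|z|^{3/2}$ only for $|z|\geq r_1$. The proof of Lemma \ref{lem.three} uses it only through the bound $C\lag v\rag^{3/2}$. Hence both results hold for $f^\de$, uniformly in small $\de$.

It follows that $(D^\de I^\de)^{1/2}$ is bounded in $L^{4/3}_{\rm loc}$. The viscous flux $\de\na f_i^\de$ tends to zero in $L^2_{\rm loc}(L^1_v)$. Thus $f^\de$ is equicontinuous in $W_1$. Along a subsequence, $f_i^\de(t)\to f_i(t)$ narrowly and locally uniformly in $t$. The limits are densities by the entropy bound. Since $R^\de_{ij}$ is bounded in $L^2(F_{ij}^\de\,dt)$, we may also assume by \cite[Theorem 5.4.4]{AGS} that $R^\de_{ij}F^\de_{ij}\,dt\to R_{ij}F_{ij}\,dt$ weakly, with
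\[
\int_s^t\!\int|R_{ij}|^2\,dF_{ij}\,dt'\leq\liminf\int_s^tD_{ij}^\de\,dt' .
\]
The identity \eqref{defR} passes to the limit.

The support of each density $f_i(t)$ contains three non-collinear points. So the assumptions of Lemma \ref{lem.three} hold for $f^\de$ near any given time, uniformly in small $\de$. In \eqref{WF}, the region $|z|<\eta$ then contributes $O(\eta^{1/2})$ for like pairs, and $O(\eta^{1/5})$ for the pair $(1,2)$ by \eqref{ui}. Away from this region the test fields are bounded and converge uniformly. This proves \eqref{WF}.

By Fatou's lemma, for a.e.\ $s$ there is a further subsequence along which $D^\de(s)$ is bounded. Along it $S^\de(s)\to S(s)$ by Lemma \ref{lem.three}. Upper semicontinuity at time $t$ now gives \eqref{EI}, for these $s$ and for $s=0$.

Finally consider \eqref{LL}. Let $\Xi$ be smooth and convex, zero on $[0,K]$, with $\Xi''$ supported in $[K,2K]$ and of integral one. Put $\Psi(x)=\int_0^xy\,\Xi''(y)\,dy\leq2K$. The kernel $c_\de=-\dv\dv a_\de=6\de^2\lag z\rag_\de^{-5}$ has integral $8\pi$. Dropping the diffusion terms, which are nonpositive, we find
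\[
\frac d{dt}\int\Xi(f^\de)\leq\eps\int\Psi(f^\de)\,(c_\de*f^\de)\leq16\pi\eps K .
\]
Since $(x-2K)_+\leq\Xi(x)\leq(x-K)_+$, \eqref{TR} follows by convexity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Existence is Lemma \ref{lem.ex}. For fixed $\eps$, the hypothesis \eqref{hyp} holds with $t_*=0$ and $b$ small. Lemma \ref{lem.max} and \eqref{relent} then give \eqref{main}. The convergence in $L^1$ follows from the Csisz\'ar-Kullback-Pinsker inequality, since $u_i/\sqrt T\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
In case (a), Lemma \ref{lem.boot} shows that $\CR(t_k)\to0$, so Lemma \ref{lem.lang} applies. The limit of the temperature follows from $\int|w|^2\Lambda\,dw=w_0^2/\Gamma(3/5)$. In case (b) we have $\eps_k^{5/2}t_k\to\infty$. By Lemma \ref{lem.boot}, the hypothesis of Lemma \ref{lem.max} holds with $b$ independent of $k$. That lemma and \eqref{relent} complete the proof.
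\end{proof}

\end{document}
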